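\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Coupling and the Mean-Field Limit for\\ Coulomb Particles with Small Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the three-dimensional Vlasov--Poisson--Fokker--Planck equation from Newton's equations for $N$ point charges whose velocities are perturbed by independent Brownian motions. The repulsive Coulomb force is not cut off, the time horizon is arbitrary, and the $k$-particle marginals converge in total variation at the rate $kN^{-1/4}$. If the noise amplitude tends to zero more slowly than $N^{-1/4}$, the limit is the Vlasov--Poisson equation. The proof rests on a coupling in which the Gaussian velocity increments of $N-1$ particles are shifted so as to cancel the force exerted by the remaining one. It applies in dimension $d\ge2$ to repulsive forces of size $|x|^{-\alpha}$ with $d/2<\alpha<d-1/2$. At fixed noise it also covers gravitation with any vanishing softening length much larger than $1/N$.
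\end{abstract}

\noindent\emph{MSC:} Primary 60K35, 35Q83; secondary 35Q84, 60H10, 82C22.\\
\emph{Keywords:} coupling, mean-field limit, propagation of chaos, Vlasov--Poisson equation, Coulomb interaction, cavity method.

\section{Introduction}

The Vlasov--Poisson equation is the basic kinetic model for plasmas and stellar systems. It is meant to describe a large number of particles, each of which responds only to the averaged field of the others. For Lipschitz forces this picture was justified long ago \cite{BH,Dob,Szn}. For the Coulomb force in three dimensions, its justification is a long-standing problem, with or without thermal noise; see the survey \cite{Jab}. The difficulty is that one close encounter can change a velocity by an amount of order one. To rule out an excess of such encounters, one seems to need the very independence of the particles that is to be proved.

In this paper we solve the problem in the presence of noise, which may vanish polynomially in the number of particles. We consider the system
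\begin{equation}\label{eq:intro}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sigma\,dB^i_t,\qquad 1\le i\le N,
\end{equation}
where $\sigma>0$ and the $B^i$ are independent Brownian motions. The initial states $Z^i_0=(X^i_0,V^i_0)$ are independent with density $f_0$, and they are independent of the $B^i$. The expected limit is
\begin{equation}\label{eq:limit}
\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=\frac{\sigma_0^2}2\Delta_vf,\qquad F_t=K*\rho_t,\qquad \rho_t=\int f_t\,dv,
\end{equation}
where $\sigma_0\ge0$ is the limit of $\sigma$.

Our coupling resembles the one that Bou-Rabee, Eberle and Zimmer \cite{BEZ} designed for Hamiltonian Monte Carlo. They bring two Hamiltonian trajectories together by shifting a Gaussian velocity, and they accept the shift with the largest probability that preserves the Gaussian law. Failure has probability at most proportional to the size of the shift, and its effect is kept small by a concave cost. We use a Girsanov shift, with the same acceptance rule, to compare two different Hamiltonian systems. The first is \eqref{eq:intro}. In the second, particle $1$ feels the other particles but does not act on them. The two systems have identical trajectories if the velocity increments of each particle $j\ge2$ are shifted by a force of size $|K(X^j-X^1)|/N$. In the second system, particle $1$ moves in a field that is independent of its own initial state and noise, and Liouville's theorem keeps its density under control however rough this field is. Close encounters are therefore rare, and the shift is small. The natural bound for its squared norm is infinite, because $K$ is not locally square integrable. But the cost of the coupling is a concave function of the squared norm, and it has a small mean.

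Here is the result in the case of main interest; it is restated in Corollary \ref{cor:3d}. Let $d=3$, $K(x)=x/|x|^3$ and $f_0\in C_c^\infty(\R^6)$. Then for every $T>0$ there is a constant $C$ such that for all $t\le T$, $k\le N$ and $\sigma\in(0,\sigma_0+1]$,
\begin{equation}\label{eq:simple}
\dTV\big(\Law(Z^1_t,\dots,Z^k_t),\,f_t^{\otimes k}\big)\ \le\ Ck\Big(\frac{N^{-1/4}}{\sigma}+|\sigma^2-\sigma_0^2|\Big).
\end{equation}
For $\sigma=\sigma_0>0$ this is a derivation of the Vlasov--Poisson--Fokker--Planck equation. For $\sigma_0=0$ and $N^{-1/4}\ll\sigma\ll1$ it is a derivation of the Vlasov--Poisson equation.

The estimate behind \eqref{eq:simple} is stronger than propagation of chaos: the law of one particle stays close to $f_t$ even after conditioning on all the others. It uses no bound on derivatives of $K$, and it extends to forces that are more singular than Coulomb's (Theorems \ref{thm:main} and \ref{thm:riesz}). For fixed noise we also obtain convergence of whole trajectories in total variation (Theorem \ref{thm:path}).

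\smallskip
Earlier work on singular forces falls into two groups. Without a cutoff, Hauray and Jabin \cite{HJ} treated forces of size $|x|^{-\alpha}$ with $\alpha<1$, Jabin and Wang \cite{JW} bounded forces, and Hauray and Salem \cite{HS} the noisy Coulomb system on the line. Serfaty and Duerinckx \cite{Ser} treated Coulomb forces for monokinetic data. Closest to our results are two papers based on hierarchies of equations. Bresch, Jabin and Soler \cite{BJS} derived the Vlasov--Poisson--Fokker--Planck equation in two dimensions for short times. Bresch, Duerinckx and Jabin \cite{BDJ} covered locally square integrable forces, with or without noise. In dimension three this means $\alpha<3/2$. We reach $\alpha<5/2$, and the Coulomb exponent is $\alpha=2$.

The second group treats the three-dimensional Coulomb force with a cutoff. Without noise, Lazarovici and Pickl \cite{LP} allowed cutoff radii $N^{-1/3+\epsilon}$, and Feistl-Held and Pickl \cite{FP} radii $N^{-5/12+\epsilon}$. With noise, radii around $N^{-1/3}$ were reached in \cite{CCS,HLP}. We are not aware of an earlier derivation of either limit equation, for general smooth data in dimension three, from particles with the full Coulomb force.

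Several ingredients of the proof have precedents besides \cite{BEZ}. Girsanov shifts have been combined with maximal couplings in the ergodic theory of stochastic PDE \cite{Mat}. Jabir, Talay and Toma\v sevi\'c \cite{JTT} introduced partial Girsanov transformations that detach a few particles from a mean-field system. They remove the forces acting on these particles as well, and this requires square integrability along Brownian paths. We remove only the forces exerted by the tagged particle, each of which carries a factor $1/N$. Lemma \ref{lem:test} is a probabilistic form of the $L^1$ contraction principle for linear Fokker--Planck equations. Lemma \ref{lem:field} is a leave-one-out argument in the style of Stein's method, cf.\ \cite{Cha}.

\smallskip
Some noise is essential for our argument. We prove nothing about the deterministic system $\sigma=0$, and \eqref{eq:simple} is void for $\sigma\le N^{-1/4}$. Remark \ref{rem:scope} explains where this threshold comes from.

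\section{Main results}\label{sec:main}

\subsection{The particle system}

Fix $d\ge2$, $T\in(0,\infty)$, and an exponent $\alpha$ with
\begin{equation}\label{eq:alpha}
\frac d2<\alpha<d-\frac12 .
\end{equation}
We first work with a Lipschitz kernel $K_\delta$ that agrees with $K$ outside a ball of radius $\delta$. The bounds will allow us to let $\delta\downarrow0$ for fixed $N$. For $N\ge2$ and $\sigma>0$, let $Z=(Z^1,\dots,Z^N)$, $Z^i=(X^i,V^i)$, solve
\begin{equation}\label{eq:sys}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=\frac1N\sum_{j\ne i}K_\delta(X^i_t-X^j_t)\,dt+\sigma\,dB^i_t,
\end{equation}
with initial law $f_0^{\otimes N}$. We identify densities with measures, and we set $\dTV(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. The quantity to be estimated is
\begin{equation}\label{eq:Delta}
\Delta(t)\ =\ \dTV\big(\Law(Z^1_t,\dots,Z^N_t),\ f_t\otimes\Law(Z^2_t,\dots,Z^N_t)\big).
\end{equation}
It is the mean distance between $f_t$ and the conditional law of $Z^1_t$ given $Z^2_t,\dots,Z^N_t$.

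\subsection{Assumptions}

\begin{assumption}\label{ass}
There are constants $a,L\in(0,\infty)$ and $\delta\in(0,1]$ such that the following holds.
\begin{itemize}
\item[(A1)] $K:\R^d\to\R^d$ is measurable, and $|K(x)|\le a(1+|x|^{-\alpha})$ for $x\ne0$.
\item[(A2)] $K_\delta$ is Lipschitz continuous, $K_\delta(x)=K(x)$ for $|x|\ge\delta$, and $|K_\delta|\le a\,k_\delta$, where
\[ k_\delta(x)=1+(|x|\vee\delta)^{-\alpha}. \]
\item[(A3)] $f$ solves \eqref{eq:limit} pointwise on $[0,T]\times\R^{2d}$. It is $C^1$, and $\nabla_v^2f$ is continuous. For each $t\le T$, $f_t$ is a probability density, and
\[
\sup_x\int\big((1+|v|)f_t+|\nabla_vf_t|\big)\,dv\le L,\qquad
\iint\big(|\nabla_vf_t|+|\Delta_vf_t|\big)\,dx\,dv\le L .
\]
\end{itemize}
\end{assumption}

Unless stated otherwise, $C$ denotes a finite constant that depends only on $d,\alpha,a,L$ and $T$, and that may change from line to line. In particular, $C$ does not depend on $N$, $\sigma$, $\delta$ or the Lipschitz constant of $K_\delta$. Since $\alpha<d$, every function $w\ge0$ with $\int w\le L\vee1$ and $\sup w\le L$ satisfies
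\begin{equation}\label{eq:conv}
\sup_y\int(1+|x-y|^{-\alpha})\,w(x)\,dx\ \le\ C .
\end{equation}
Taking $w=\rho_t$ shows that $|F|\le C$.

\begin{example}[Riesz forces]\label{ex:riesz}
Conditions (A1) and (A2) hold with $a=1$ for
\begin{equation}\label{eq:riesz}
K(x)=\pm\frac{x}{|x|^{\alpha+1}},\qquad K_\delta(x)=\pm\frac{x}{(|x|\vee\delta)^{\alpha+1}} .
\end{equation}
The plus sign gives a repulsive force. The Coulomb exponent $\alpha=d-1$ satisfies \eqref{eq:alpha} for every $d\ge3$.
\end{example}

\begin{example}[Global solutions in dimension three]\label{ex:global}
Let $d=3$, $K(x)=\pm x/|x|^3$ and $\sigma_0\ge0$, and let $f_0\in C_c^\infty(\R^6)$ be a probability density. Then \eqref{eq:limit} has a solution that satisfies (A3) for every $T$. This follows from the existence theorems in \cite{Bou,LiP,Pf} by a standard bootstrap, which is recalled in Appendix \ref{app}.
\end{example}

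\subsection{Coupling}\label{sec:coupling}

\subsubsection{The cavity system}
Let $\bar Z=(\bar Z^1,\dots,\bar Z^N)$ have initial law $f_0^{\otimes N}$ and solve
\begin{equation}\label{eq:cav}
d\bar X^i_t=\bar V^i_t\,dt,\qquad d\bar V^i_t=\frac1N\sum_{j\notin\{1,i\}}K_\delta(\bar X^i_t-\bar X^j_t)\,dt+\sigma\,d\bar B^i_t,\qquad1\le i\le N.
\end{equation}
The particles $2,\dots,N$ form a closed system, which we call the \emph{bath}. Let $\cG$ be the $\sigma$-algebra generated by their trajectories on $[0,T]$. It is independent of $(\bar Z^1_0,\bar B^1)$. Particle $1$ is a \emph{test particle} in the $\cG$-measurable field
\[
\bar F_t(x)=\frac1N\sum_{j\ge2}K_\delta(x-\bar X^j_t).
\]
The only information about the bath that enters our bounds is its mean path length,
\begin{equation}\label{eq:S}
S\ =\ 1+E\int_0^T|\bar V^N_t|\,dt\ \in\ [1,\infty].
\end{equation}

\subsubsection{Shifting the velocities}
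Set $u^1=0$ and
\begin{equation}\label{eq:u}
u^j_t=\frac1{N\sigma}K_\delta(\bar X^j_t-\bar X^1_t)\quad(j\ge2),\qquad Q_t=\int_0^t|u_s|^2ds,\qquad \cE_t=\exp\Big(\int_0^tu_s\cdot d\bar B_s-\frac{Q_t}2\Big).
\end{equation}
Then $\bar Z$ solves the original system \eqref{eq:sys} driven by the shifted noise $B=\bar B-\int u\,ds$. The shift $u$ is bounded. By Girsanov's theorem, $B$ is a Brownian motion on $[0,t]$ under the measure $\cE_t\,dP$, and the initial law is unchanged. Hence under this measure $\bar Z$ has the law of $Z$ on $[0,t]$.

We accept the shift by the same rule as in \cite{BEZ}. Fix $t\le T$, let $\mathcal U$ be an independent uniform variable on $(0,1)$, and put
\[
\eps(t)=E\big[(1-\cE_t)^+\big]=E\big[(\cE_t-1)^+\big].
\]
If $\mathcal U\le\cE_t$, set $Z=\bar Z$ on $[0,t]$. Otherwise, draw $Z$ independently from the law of $\bar Z$ under $(\cE_t-1)^+dP/\eps(t)$. For every measurable set $A$ of paths,
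\[
P[Z\in A]=E\big[(\cE_t\wedge1)1_A(\bar Z)\big]+E\big[(\cE_t-1)^+1_A(\bar Z)\big]=E\big[\cE_t1_A(\bar Z)\big].
\]
So we have a coupling of \eqref{eq:sys} and \eqref{eq:cav}, and
\begin{equation}\label{eq:fail}
P\big[Z_s=\bar Z_s\text{ for all }s\le t\big]\ \ge\ 1-\eps(t).
\end{equation}

\subsection{Convergence for regularized forces}

Define
\begin{equation}\label{eq:beta}
\beta=\frac{d-\frac12-\alpha}{d-1},\qquad \theta=\min\big(S^{1/2}N^{-\beta},\ N^{-1/2}\delta^{d/2-\alpha}\big).
\end{equation}
For the Coulomb force in dimension three, $\beta=1/4$.

\begin{theorem}[Conditional propagation of chaos]\label{thm:main}
Suppose that Assumption \ref{ass} holds. Then for all $N\ge2$, $\sigma>0$ and $t\in[0,T]$,
\begin{equation}\label{eq:main}
\Delta(t)+\eps(t)\ \le\ C\,\Theta,\qquad\text{where}\quad \Theta=\frac\theta\sigma+N^{-(d-\alpha)/d}+\delta^{d-\alpha}+|\sigma^2-\sigma_0^2| .
\end{equation}
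\end{theorem}

The proof is given in Section \ref{sec:proofsmain}. The first entry in the minimum defining $\theta$ is useful when $S$ is bounded uniformly in $\delta$. The second one needs no information about the bath at all.

\begin{remark}[Marginals and empirical measure]\label{rem:chaos}
For any exchangeable system, a bound on $\Delta(t)$ gives the usual forms of chaos. Projecting \eqref{eq:Delta} onto the first $k$ particles and using induction on $k$ gives
\begin{equation}\label{eq:marg}
\dTV\big(\Law(Z^1_t,\dots,Z^k_t),f_t^{\otimes k}\big)\le k\,\Delta(t).
\end{equation}
Moreover, if $|\varphi|\le1$ and $\xi_j=\varphi(Z^j_t)-\int\varphi f_t$, then
\[
E\Big[\Big(\frac1N\sum_j\xi_j\Big)^2\Big]=\frac{E[\xi_1^2]}N+E\Big[\xi_1\cdot\frac1N\sum_{j\ge2}\xi_j\Big]\le\frac4N+8\Delta(t).
\]
\end{remark}

\subsection{Quantitative bounds for singular forces}\label{sec:singular}

For repulsive forces, the energy controls $S$ and the regularization can be removed.

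\begin{theorem}[Mean-field limit without cutoff]\label{thm:riesz}
Let $K(x)=x/|x|^{\alpha+1}$ with $\alpha$ as in \eqref{eq:alpha}. Suppose that (A3) holds and that $\iint|v|^2f_0<\infty$. Then \eqref{eq:intro} has a unique global solution without collisions. For this solution, and for all $N\ge2$, $\sigma\in(0,\sigma_0+1]$ and $t\le T$,
\[
\Delta(t)\ \le\ C\Big(\frac{N^{-\beta}}\sigma+|\sigma^2-\sigma_0^2|\Big).
\]
Here $C$ also depends on $\sigma_0$ and on $\iint|v|^2f_0$.
\end{theorem}

For $\sigma_0>0$, let $\mathsf P$ be the law on $C([0,T],\R^{2d})$ of the nonlinear diffusion
\begin{equation}\label{eq:mkv}
dX_t=V_t\,dt,\qquad dV_t=F_t(X_t)\,dt+\sigma_0\,dB_t,\qquad(X_0,V_0)\sim f_0 .
\end{equation}
Since $F$ is bounded, $\mathsf P$ exists and is unique by Girsanov's theorem.

\begin{theorem}[Convergence of trajectories]\label{thm:path}
In the setting of Theorem \ref{thm:riesz}, let $\sigma=\sigma_0>0$. Then, with $C$ depending on the same quantities,
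\[
\dTV\big(\Law((Z^1_t,\dots,Z^k_t)_{t\le T}),\,\mathsf P^{\otimes k}\big)\ \le\ CkN^{-\beta'},\qquad \beta'=\beta\,\frac{d-\frac12-\alpha}{2d-1-\alpha}.
\]
\end{theorem}

We have not tried to optimize $\beta'$. In dimension three the results read as follows.

\begin{corollary}[Coulomb and Newton forces]\label{cor:3d}
Let $d=3$, let $f$ be as in Example \ref{ex:global}, and let $T<\infty$. Write $\mathsf d_k$ for the supremum over $t\le T$ of the left side of \eqref{eq:marg}. There is a constant $C$, depending only on $f_0$, $\sigma_0$ and $T$, with the following properties.
\begin{itemize}
\item[(i)] \emph{Vlasov--Poisson--Fokker--Planck.} For the system \eqref{eq:intro} with $K(x)=x/|x|^3$ and $\sigma=\sigma_0>0$, we have $\mathsf d_k\le CkN^{-1/4}$.
\item[(ii)] \emph{Vlasov--Poisson.} For the same system with $\sigma_0=0$ and $\sigma\in(0,1]$, we have $\mathsf d_k\le Ck(N^{-1/4}\sigma^{-1}+\sigma^2)$. The choice $\sigma=N^{-1/12}$ gives $\mathsf d_k\le CkN^{-1/6}$.
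\item[(iii)] \emph{Gravitation.} For the system \eqref{eq:sys} with $K_\delta(x)=-x/(|x|\vee\delta)^3$ and $\delta\in(0,1]$, we have
\[
\mathsf d_k\le Ck\big((N\delta\sigma^2)^{-1/2}+N^{-1/3}+\delta+|\sigma^2-\sigma_0^2|\big).
\]
\end{itemize}
\end{corollary}

The proofs of the results in this subsection are given in Section \ref{sec:proofssingular}.

\begin{remark}[Scope of the coupling]\label{rem:scope}
The following heuristic is not used in the proofs. In unit time, the closest approach of a typical particle to any other one is of order $b=N^{-1/(d-1)}$. This encounter lasts for a time $b$ and contributes $b^{1-2\alpha}/(N\sigma)^2=N^{-2\beta}/\sigma^2$ to $Q_T$. So the conditions $\alpha<d-1/2$ and $\sigma\gg N^{-\beta}$ appear to be the limits of this coupling. We do not claim that they are the limits of the mean-field approximation. For attractive forces we have no bound on $S$ that is uniform in $\delta$, which is why a softening remains in Corollary \ref{cor:3d}(iii).
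\end{remark}

\section{A priori estimates}\label{sec:apriori}

Assumption \ref{ass} is in force in this section and the next two. The four lemmas stated here are proved in Section \ref{sec:proofsapriori}.

\subsection{Bounds for the failure probability}

A Gaussian shift fails with a probability that is controlled by a concave function of its squared norm.

\begin{lemma}\label{lem:shift}
Let $W$ be a Brownian motion, let $u$ be bounded and progressively measurable, and set $Q_t=\int_0^t|u_s|^2ds$ and $\cE_t=\exp(\int_0^tu\cdot dW-Q_t/2)$. Then
\[
E\big[(1-\cE_t)^+\big]\ \le\ 4\,E\big[\min(1,Q_t^{1/2})\big].
\]
\end{lemma}

\subsection{Bounds for the test particle}

The function $f$ solves the forward equation of the test particle up to a source term:
\begin{equation}\label{eq:h}
\partial_tf+v\cdot\nabla_xf+\bar F\cdot\nabla_vf-\frac{\sigma^2}2\Delta_vf\ =\ h,\qquad h:=(\bar F-F)\cdot\nabla_vf+\frac{\sigma_0^2-\sigma^2}2\Delta_vf .
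\end{equation}
Let $H_t=\int_0^t\int|h_s(z)|\,dz\,ds$, where $z=(x,v)$. This random variable is $\cG$-measurable. After discarding mass at most $H_t$, the conditional law of the test particle lies below $f_t$.

\begin{lemma}\label{lem:test}
There is a non-increasing process $(M_t)_{t\le T}$ with values in $[0,1]$ and $M_0=1$ such that for all $t\le T$ and all measurable $\varphi\ge0$, which may depend on the bath,
\begin{align}
E\big[M_t\,\varphi(\bar Z^1_t)\,\big|\,\cG\big]&\le\int\varphi\,f_t\,dz,\label{eq:dom}\\
E\big[1-M_t\,\big|\,\cG\big]&\le H_t.\label{eq:mass}
\end{align}
In particular,
\begin{equation}\label{eq:condTV}
\dTV\big(\Law(\bar Z^1_t\,|\,\cG),\,f_t\big)\le H_t .
\end{equation}
\end{lemma}

With the weight $M$, close encounters can be estimated as for a particle with density $f$.

\begin{lemma}\label{lem:enc}
Let $j\ge2$, $Y=\bar X^j-\bar X^1$, $r\in[0,1]$ and $t\le T$. Then
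\begin{align}
E\Big[M_t\int_0^tk_\delta(Y_s)^2\,1_{\{|Y_s|\ge r\}}\,ds\Big]&\le C\,(r\vee\delta)^{d-2\alpha},\label{eq:far}\\
E\Big[M_t\Big(\int_0^tk_\delta(Y_s)^2\,1_{\{|Y_s|<r\}}\,ds\Big)^{1/2}\Big]&\le C\,S^{1/2}\,r^{d-\frac12-\alpha}\qquad(r>0).\label{eq:near}
\end{align}
Consequently, the shift \eqref{eq:u} satisfies
\begin{equation}\label{eq:Q}
E\big[M_t\,Q_t^{1/2}\big]\ \le\ C\,\theta/\sigma .
\end{equation}
\end{lemma}

\subsection{Bounds for the force field}

The next lemma bounds the fluctuations of the field. It is important that the bound is linear in $\Delta(t)$ and $\eps(t)$, with a constant that does not depend on the regularization.

\begin{lemma}\label{lem:field}
Let $J:\R^d\to\R^d$ be measurable with $|J(x)|\le a(1+|x|^{-\alpha})$ for $x\ne0$. Let $w\ge0$ be a deterministic function with $\int w\le L\vee1$ and $\sup w\le L$. Then for $t\le T$,
\[
E\int\Big|\frac1N\sum_{j\ge2}J(x-\bar X^j_t)-J*\rho_t(x)\Big|\,w(x)\,dx\ \le\ C\big(\Delta(t)+\eps(t)+N^{-(d-\alpha)/d}\big).
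\]
\end{lemma}

\section{Proofs of a priori bounds}\label{sec:proofsapriori}

\begin{proof}[Proof of Lemma \ref{lem:shift}]
Let $m_s=\int_0^su\cdot dW$ and $\tau=t\wedge\inf\{s:Q_s\ge1\}$. On $\{Q_t<1\}$ we have $\tau=t$ and $(1-\cE_t)^+\le|m_\tau|+Q_t/2$. Hence
\[
E\big[(1-\cE_t)^+\big]\le P[Q_t\ge1]+\tfrac12E[Q_t;Q_t<1]+E|m_\tau| .
\]
The first two terms add up to at most $E[\min(1,Q_t^{1/2})]$. Lenglart's inequality \cite[Ch.~IV, Prop.~4.7]{RY}, applied to $m^2$ with exponent $1/2$, gives $E|m_\tau|\le3E[Q_\tau^{1/2}]$. Finally, $Q_\tau=Q_t\wedge1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:test}]
Since $(\bar Z^1_0,\bar B^1)$ is independent of $\cG$, we may freeze the bath. Then $\bar F$ is a deterministic field that is bounded, continuous, and Lipschitz in $x$, and $h$ is a deterministic locally bounded function. For $\lambda>0$ set
\[
\kappa_\lambda=\frac{|h|}{f+\lambda},\qquad M^\lambda_t=\exp\Big(-\int_0^t\kappa_\lambda(s,\bar Z^1_s)\,ds\Big).
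\]

Fix $t\le T$. For each path of $\bar B^1$, the pair $(\bar X^1,\bar V^1-\sigma\bar B^1)$ solves an ordinary differential equation with a Lipschitz, divergence-free vector field. So the map $\bar Z^1_0\mapsto\bar Z^1_t$ is a homeomorphism of $\R^{2d}$ that preserves Lebesgue measure. The trajectory that is at $z$ at time $t$ is $s\mapsto Z^{*}_{t-s}$, where $Z^*=(X^*,V^*)$ solves
\begin{equation}\label{eq:back}
dX^*_s=-V^*_s\,ds,\qquad dV^*_s=-\bar F_{t-s}(X^*_s)\,ds+\sigma\,dB^*_s,\qquad Z^*_0=z,
\end{equation}
and $B^*_s=\bar B^1_{t-s}-\bar B^1_t$ is a Brownian motion. A change of variables gives
\[
E\big[M^\lambda_t\varphi(\bar Z^1_t)\big]=\int\varphi(z)\,E\Big[f_0(Z^*_t)\exp\Big(-\int_0^t\kappa_\lambda(t-s,Z^*_s)\,ds\Big)\Big]dz .
\]
By It\^o's formula and \eqref{eq:h}, the process $f_{t-s}(Z^*_s)$ has drift $-h_{t-s}(Z^*_s)$. Therefore
\[
\big(f_{t-s}(Z^*_s)+\lambda\big)\exp\Big(-\int_0^s\kappa_\lambda(t-r,Z^*_r)\,dr\Big),\qquad s\le t,
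\]
has a drift equal to a positive multiple of $-h-|h|\le0$. It is a non-negative local supermartingale, hence a supermartingale, and it starts at $f_t(z)+\lambda$. We obtain
\begin{equation}\label{eq:domlambda}
E\big[M^\lambda_t\varphi(\bar Z^1_t)\big]\le\int\varphi\,(f_t+\lambda)\,dz .
\end{equation}
Using \eqref{eq:domlambda} at time $s$ with $\varphi=\kappa_\lambda(s,\cdot)$,
\begin{equation}\label{eq:masslambda}
E\big[1-M^\lambda_t\big]=\int_0^tE\big[M^\lambda_s\,\kappa_\lambda(s,\bar Z^1_s)\big]ds\le\int_0^t\!\int|h_s|\,dz\,ds=H_t .
\end{equation}

As $\lambda\downarrow0$, $M^\lambda$ decreases to a process $M$. Passing to the limit in \eqref{eq:masslambda} gives \eqref{eq:mass}. The bound \eqref{eq:domlambda} gives \eqref{eq:dom} for integrable $\varphi$, and then for all $\varphi\ge0$ by monotone convergence. Finally, the measure $A\mapsto E[M_t;\bar Z^1_t\in A]$ has mass at least $1-H_t$, and it lies below both $f_t$ and the law of $\bar Z^1_t$. This proves \eqref{eq:condTV}.
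\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:enc}]
We repeatedly use that $M_t\le M_s$ for $s\le t$, and that $\bar Z^j$ is $\cG$-measurable.

\emph{(i) Distant encounters.} By \eqref{eq:dom}, the left side of \eqref{eq:far} is at most
\[
T\sup_{s,x}\int_{|y|\ge r}k_\delta(y)^2\rho_s(x-y)\,dy\ \le\ 4T+4TL\int_{r\le|y|\le1}(|y|\vee\delta)^{-2\alpha}dy .
\]
Since $2\alpha>d$, this is bounded by $C(r\vee\delta)^{d-2\alpha}$.

\emph{(ii) Close encounters.} For $b\in(0,1]$, let $\tau(b)=\int_0^t1_{\{|Y_s|\le b\}}ds$. By \eqref{eq:dom} and (A3),
\begin{equation}\label{eq:occ}
E[M_t\,\tau(b)]\le Cb^d .
\end{equation}
Let $\chi(y)=\min(1,(2-|y|/b)^+)$. If $\tau(b)>0$, then $\chi(Y_s)=1$ for some $s\le t$. The path $Y$ is $C^1$ with derivative $\bar V^j-\bar V^1$. Hence
\[
1_{\{\tau(b)>0\}}\ \le\ \chi(Y_0)+\frac1b\int_0^t1_{\{|Y_s|\le2b\}}\big(|\bar V^1_s|+|\bar V^j_s|\big)\,ds .
\]
By \eqref{eq:dom} and (A3) again,
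\[
E\big[M_s1_{\{|Y_s|\le2b\}}(|\bar V^1_s|+|\bar V^j_s|)\,\big|\,\cG\big]\le Cb^d(1+|\bar V^j_s|),
\]
and $E[\chi(Y_0)]\le Cb^d$. The bath is exchangeable, so the definition \eqref{eq:S} of $S$ yields
\begin{equation}\label{eq:hit}
E[M_t;\,\tau(b)>0]\le CS\,b^{d-1}.
\end{equation}
The Cauchy--Schwarz inequality, \eqref{eq:occ} and \eqref{eq:hit} give
\[
E\big[M_t\,\tau(b)^{1/2}\big]\le CS^{1/2}b^{d-\frac12}.
\]
Now let $b_n=2^{-n}r$. We have $k_\delta(y)^21_{\{|y|<r\}}\le C\sum_{n\ge0}b_n^{-2\alpha}1_{\{|y|\le b_n\}}$. By subadditivity of the square root, the left side of \eqref{eq:near} is at most
\[
C\sum_{n\ge0}b_n^{-\alpha}E\big[M_t\,\tau(b_n)^{1/2}\big]\le CS^{1/2}\sum_{n\ge0}b_n^{d-\frac12-\alpha}.
\]
The series converges because $\alpha<d-1/2$, and \eqref{eq:near} follows.

\emph{(iii) The total shift.} Let $I_j$ and $I_j'$ be the time integrals in \eqref{eq:far} and \eqref{eq:near}, respectively. Then
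\[
Q_t^{1/2}\le\frac a{N\sigma}\Big(\Big(\sum_{j\ge2}I_j\Big)^{1/2}+\sum_{j\ge2}(I'_j)^{1/2}\Big).
\]
We apply the Cauchy--Schwarz inequality and \eqref{eq:far} to the first term, and \eqref{eq:near} to the second. For $r>0$ this gives
\[
E\big[M_tQ_t^{1/2}\big]\le\frac C\sigma\Big(N^{-1/2}r^{\frac d2-\alpha}+S^{1/2}r^{d-\frac12-\alpha}\Big).
\]
For $r=N^{-1/(d-1)}$, the right side is at most $CS^{1/2}N^{-\beta}/\sigma$. For $r=0$, the integrals $I'_j$ vanish and we get the bound $CN^{-1/2}\delta^{d/2-\alpha}/\sigma$ instead. This proves \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:field}]
By \eqref{eq:conv}, the integral in the statement is bounded by $C$, whatever the positions of the particles. By \eqref{eq:fail}, we may therefore replace $\bar X^j_t$ by $X^j_t$ at a cost of $C\eps(t)$. Including the term $j=1$ in the sum costs $C/N$. So it suffices to bound $E\int|G|\,w\,dx$, where
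\[
G(x)=\frac1N\sum_{j=1}^N\xi_j(x),\qquad \xi_j(x)=J(x-X^j_t)-J*\rho_t(x).
\]

For $\eta\ge1/N$ let $\psi(y)=y/(|y|\vee\eta)$. Then
\[
|\psi|\le1,\qquad |y|\le y\cdot\psi(y)+\eta,\qquad|\psi(y)-\psi(y')|\le\min(2,|y-y'|/\eta).
\]
Let $G'=G-\xi_1/N$, which depends only on $X^2_t,\dots,X^N_t$. The system \eqref{eq:sys} is exchangeable, so
\[
E\int|G|\,w\,dx\ \le\ C\eta+E\int\xi_1\cdot\psi(G)\,w\,dx\ \le\ C\eta+\mathrm I+\mathrm{II},
\]
where
\[
\mathrm I=E\int\xi_1\cdot\psi(G')\,w\,dx,\qquad \mathrm{II}=E\int|\xi_1|\min\Big(2,\frac{|\xi_1|}{N\eta}\Big)\,w\,dx .
\]

The integral in $\mathrm I$ is a function of $(X^1_t,\dots,X^N_t)$ that is bounded by $C$, again by \eqref{eq:conv}. It has mean zero under $f_t\otimes\Law(Z^2_t,\dots,Z^N_t)$. Hence $|\mathrm I|\le C\Delta(t)$.

To estimate $\mathrm{II}$, let $m=N\eta\ge1$ and note that $|\xi_1(x)|\le C(1+|x-X^1_t|^{-\alpha})$. Splitting the integral at the distances $m^{-1/\alpha}$ and $1$ from $X^1_t$, we find
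\[
\mathrm{II}\le C\int_{|y|\le m^{-1/\alpha}}|y|^{-\alpha}dy+\frac Cm\int_{m^{-1/\alpha}\le|y|\le1}|y|^{-2\alpha}dy+\frac Cm\ \le\ C\,m^{-(d-\alpha)/\alpha}.
\]
The last step uses $d/2<\alpha<d$. The choice $\eta=N^{-(d-\alpha)/d}$ gives $m^{-(d-\alpha)/\alpha}=\eta$, and the lemma follows.
\end{proof}

\section{Proof of the main result}\label{sec:proofsmain}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $D(t)=E[H_t]$. It is finite by (A3) and the boundedness of $\bar F$ and $F$. We bound $\eps$ and $\Delta$ in terms of $D$, and then close the estimate with Gronwall's lemma.

\emph{(i) The coupling.} We have $\min(1,Q_t^{1/2})\le(1-M_t)+M_tQ_t^{1/2}$. Lemma \ref{lem:shift}, \eqref{eq:mass} and \eqref{eq:Q} therefore give
\begin{equation}\label{eq:p1}
\eps(t)\le4D(t)+C\theta/\sigma .
\end{equation}

\emph{(ii) The conditional law.} By \eqref{eq:condTV},
\[
\dTV\big(\Law(\bar Z_t),\ f_t\otimes\Law(\bar Z^2_t,\dots,\bar Z^N_t)\big)\le D(t).
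\]
By \eqref{eq:fail}, replacing $\bar Z$ with $Z$ changes each of these two measures by at most $\eps(t)$. Thus
\begin{equation}\label{eq:p2}
\Delta(t)\le D(t)+2\eps(t).
\end{equation}

\emph{(iii) The source term.} Let $w_s(x)=\int|\nabla_vf_s(x,v)|\,dv$. By \eqref{eq:h} and (A3),
\[
E\int|h_s|\,dz\le E\int|\bar F_s-F_s|\,w_s\,dx+L|\sigma^2-\sigma_0^2| .
\]
The kernels $K_\delta$ and $K$ agree outside the ball of radius $\delta$, so $|K_\delta*\rho_s-F_s|\le C\delta^{d-\alpha}$. Lemma \ref{lem:field} with $J=K_\delta$ and $w=w_s$ now gives
\[
E\int|h_s|\,dz\le C\big(\Delta(s)+\eps(s)+N^{-(d-\alpha)/d}+\delta^{d-\alpha}+|\sigma^2-\sigma_0^2|\big).
\]
By \eqref{eq:p1} and \eqref{eq:p2}, the right side is at most $C(D(s)+\Theta)$. Integrating over $s$,
\[
D(t)\le C\int_0^t\big(D(s)+\Theta\big)\,ds .
\]
Gronwall's lemma yields
\begin{equation}\label{eq:p3}
D(T)\le C\,\Theta ,
\end{equation}
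and \eqref{eq:main} follows from \eqref{eq:p1} and \eqref{eq:p2}.
\end{proof}

\section{Proofs of results in Section \ref{sec:singular}}\label{sec:proofssingular}

In the first two proofs, $C$ may also depend on $\sigma_0$ and $\iint|v|^2f_0$.

\begin{proof}[Proof of Theorem \ref{thm:riesz}]
Let $K_\delta$ be the repulsive kernel in \eqref{eq:riesz}. Since $\alpha>d/2\ge1$, we have $K_\delta=-\nabla g_\delta$ with
\[
g_\delta(x)=\int_{|x|}^\infty\frac{s\,ds}{(s\vee\delta)^{\alpha+1}},\qquad 0\le g_\delta(x)\le\frac{|x|^{1-\alpha}}{\alpha-1}.
\]
Moreover, $g_\delta(x)\ge\delta^{1-\alpha}/(\alpha-1)$ for $|x|\le\delta$. By It\^o's formula, the energy
\[
\mathcal H_t=\frac12\sum_i|V^i_t|^2+\frac1N\sum_{i<j}g_\delta(X^i_t-X^j_t)
\]
of the system \eqref{eq:sys} is the sum of a local martingale and $Nd\sigma^2t/2$. Since $\rho_0$ is a bounded probability density, $E[\mathcal H_0]\le CN$ uniformly in $\delta$. As $\mathcal H\ge0$, localization and Fatou's lemma give
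\begin{equation}\label{eq:energy}
E[\mathcal H_\tau]\le CN\qquad\text{for every stopping time }\tau\le T .
\end{equation}
The same computation applies to the $N-1$ particles of the bath. By exchangeability it shows that $E[|\bar V^N_t|^2]\le C$, and so $S\le C$ uniformly in $N$ and $\delta$.

Let $\tau_\delta$ be the first time at which two particles in \eqref{eq:sys} are within distance $\delta$. By \eqref{eq:energy},
\begin{equation}\label{eq:nocoll}
P[\tau_\delta\le T]\le CN^2\delta^{\alpha-1},
\end{equation}
which tends to zero as $\delta\downarrow0$ for fixed $N$. Up to time $\tau_\delta$, the equations \eqref{eq:intro} and \eqref{eq:sys} coincide. The energy argument works for any time horizon. Hence \eqref{eq:intro} has a unique global solution without collisions, and on $[0,T]$ this solution agrees with that of \eqref{eq:sys} outside the event in \eqref{eq:nocoll}. The values of $\Delta(t)$ for the two systems thus differ by at most $2P[\tau_\delta\le T]$.

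We apply Theorem \ref{thm:main} with $\theta\le CN^{-\beta}$ and let $\delta\downarrow0$. It remains to note that $(d-\alpha)/d\ge\beta$ because $\alpha\ge d/2$, so that $N^{-(d-\alpha)/d}\le(\sigma_0+1)N^{-\beta}/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}]
Let $r=N^{-\beta/(2d-1-\alpha)}$. Choose $\delta\le r$ so small that $\delta^{d-\alpha}$ and the probability in \eqref{eq:nocoll} are at most $N^{-\beta}$. It then suffices to consider the system \eqref{eq:sys}, and we have $S\le C$ and $\Theta\le CN^{-\beta}$.

Let $\Delta^{\mathrm{path}}$ be defined like $\Delta(t)$, with trajectories on $[0,T]$ in place of states and with $\mathsf P$ in place of $f_t$. As in \eqref{eq:marg}, it suffices to show that $\Delta^{\mathrm{path}}\le CN^{-\beta'}$. Given $\cG$, the test particle becomes a solution of \eqref{eq:mkv} after a Girsanov transformation with the bounded shift $(F_s-\bar F_s)(\bar X^1_s)/\sigma$. Write $\|\cdot\|$ for the norm of $L^2([0,T])$. Arguing as in steps (i) and (ii) of the proof of Theorem \ref{thm:main}, we get
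\begin{equation}\label{eq:path}
\Delta^{\mathrm{path}}\le2\eps(T)+4D(T)+\frac4\sigma E\big[M_T\,\|(\bar F-F)(\bar X^1)\|\big].
\end{equation}
The first two terms are at most $CN^{-\beta}$ by \eqref{eq:main} and \eqref{eq:p3}.

For the last term, split both kernels at radius $r$. By Minkowski's inequality and \eqref{eq:near}, the part of $\bar F$ that comes from distances below $r$ contributes at most $Cr^{d-1/2-\alpha}$. The corresponding part of $F$ is bounded by $Cr^{d-\alpha}$. With $J(x)=K(x)1_{\{|x|\ge r\}}$, what remains of $\bar F-F$ is
\[
G_s(x)=\frac1N\sum_{j\ge2}J(x-\bar X^j_s)-J*\rho_s(x).
\]
We have $|G_s|\le Cr^{-\alpha}$. By \eqref{eq:dom}, Lemma \ref{lem:field} with $w=\rho_s$, and \eqref{eq:main},
\[
E\big[M_T\|G(\bar X^1)\|^2\big]\le Cr^{-\alpha}\int_0^TE\int|G_s|\,\rho_s\,dx\,ds\le Cr^{-\alpha}N^{-\beta}.
\]
So the last term in \eqref{eq:path} is at most $C(r^{d-1/2-\alpha}+r^{-\alpha/2}N^{-\beta/2})$. By the choice of $r$, both summands equal $N^{-\beta'}$. Since $\beta'\le\beta$, the proof is complete.
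\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3d}]
Here $d=3$, $\alpha=2$ and $\beta=1/4$, and (A3) holds by Example \ref{ex:global}. Parts (i) and (ii) follow from Theorem \ref{thm:riesz} and \eqref{eq:marg}. Part (iii) follows from Theorem \ref{thm:main} with $\theta\le(N\delta)^{-1/2}$, and \eqref{eq:marg}.
\end{proof}

\appendix
\section{Regularity of the limit equation}\label{app}

\begin{proof}[Proof for Example \ref{ex:global}]
We use two existence theorems, each valid for both signs of the force in dimension three.
\begin{itemize}
\item For $\sigma_0=0$ and non-negative $f_0\in C^1_c$, equation \eqref{eq:limit} has a global $C^1$ solution whose support is bounded on bounded time intervals \cite{Pf}; see also \cite{LiP}.
\item For $\sigma_0>0$ and non-negative $f_0\in L^1\cap L^\infty$ with a finite velocity moment of some order larger than $6$, it has a global solution in $C([0,\infty),L^1)$ whose field $F$ is bounded on $[0,T]\times\R^3$ for every $T$ \cite{Bou}.
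\end{itemize}
In both cases $F$ is bounded on $[0,T]\times\R^3$. Regarding $F$ as given, $f$ is the solution of a linear equation, and
\begin{equation}\label{eq:rep}
f_t(z)=E\big[f_0(Z^*_t)\big],
\end{equation}
where $Z^*$ solves \eqref{eq:back} with $F$ and $\sigma_0$ in place of $\bar F$ and $\sigma$. In the rest of this proof, constants may depend on $f_0$, $\sigma_0$ and $T$.

If $Z^*_t$ lies in the support of $f_0$, then $|z|\le C(1+\sigma_0\sup_{s\le t}|B^*_s|)$. This event has probability at most $Ce^{-c|z|^2}$. Hence $f_t(z)\le Ce^{-c|z|^2}$, the density $\rho_t$ is bounded, and $F_t$ is log-Lipschitz, uniformly in $t\le T$.

The noise cancels in the difference of two solutions of \eqref{eq:back}. So Osgood's inequality shows that $z\mapsto Z^*_t$ is locally H\"older continuous with some exponent $\gamma\in(0,1)$, uniformly in $z$, $t$ and the noise. By \eqref{eq:rep}, $f_t$ and $\rho_t$ are $C^\gamma$, with local norms that decay like a Gaussian. Schauder's estimate gives $F_t\in C^{1,\gamma}$. Then the derivative of $z\mapsto Z^*_t$ is bounded and $\gamma$-H\"older, uniformly in the noise. It follows in the same way that $\rho_t\in C^{1,\gamma}$ and $F_t\in C^{2,\gamma}$. One more step shows that $f_t\in C^{2,\gamma}$, with Gaussian decay of the derivatives up to order two.

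All these bounds are uniform in $t\le T$. By interpolation with the continuity of $t\mapsto f_t$ in $L^1$, the field $F$ and the first two derivatives of $f$ in $(x,v)$ are jointly continuous. The equation then shows that $\partial_tf$ is continuous. Thus (A3) holds.
\end{proof}

\end{document}
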